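\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Zb{{\mathbb Z}}
\def\Rb{{\mathbb R}}
\def\Pb{{\mathbb P}}
\def\Eb{{\mathbb E}}
\def\Qb{{\mathbb Q}}
\def\F{{\mathcal F}}
\def\W{{\mathcal W}}
\def\be{\beta}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\ph{\varphi}

\begin{document}
\title{Monotonicity of the speed for excited random walks\\ with arbitrary steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider walks on $\Zb^d$ that take a step of law $\mu$ when they eat a cookie and a step of law $\nu$ otherwise. We prove that adding cookies never decreases the frequency of $\mu$-steps. The two laws and the arrangement of the cookies are arbitrary, and no coordinate of the walk needs to be a random walk. With one cookie per site, we deduce laws of large numbers for the range and the position, with a variational formula for the limits. For bounded steps and $d\ge2$, the velocity is strictly monotone in the excitation if $\nu$ is genuinely $d$-dimensional and the two drifts are neither equal nor exactly opposite. This covers excitation in every direction. For the nearest neighbor walk with opposite drifts along an axis, the speed vanishes at exactly one value of the excitation when $d\ge6$.
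\end{abstract}

\section{Introduction}

\subsection{Excited random walk with two step laws}

The excited random walk of Benjamini and Wilson \cite{BW} drifts to the right on its first visit to a site and has no drift on later visits. Its speed is positive for $d\ge2$ \cite{BW,BR}, and one expects it to increase with the excitation. The difficulty is that two walks with different excitations eat different cookies, so the natural couplings do not keep them ordered. The proofs in \cite{vdHH,Hol,Pham} work in high dimension, and use the fact that the other $d-1$ coordinates form a simple random walk. We study a model that has no such structure.

Let $\mu$ and $\nu$ be two probability measures on $\Zb^d$, $d\ge1$. Their means, when they exist, are denoted by $m_\mu$ and $m_\nu$. An \emph{environment} is a family $\be=(\be_k(y))_{k\ge1,\,y\in\Zb^d}$ of numbers in $[0,1]$. The walk $(Y_n)$ moves as follows:
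\begin{itemize}
\item its $k$-th departure from $y$ is \emph{excited} with probability $\be_k(y)$;
\item an excited step has law $\mu$, and any other step has law $\nu$.
\end{itemize}
We set $\ep_n=1$ if the step from $Y_n$ to $Y_{n+1}$ is excited, and $\ep_n=0$ otherwise. We write
\[
N_n=\ep_0+\dots+\ep_{n-1},\qquad \F_n=\si(Y_0,\dots,Y_n,\ep_0,\dots,\ep_{n-1}).
\]
The law of the walk started at $y$ is $\Pb_{y,\be}$, and $\Pb_\be=\Pb_{0,\be}$.

For $b\in[-1,1]^d$, let $\mu_b(e)=(1+b\cdot e)/(2d)$ for the $2d$ unit vectors $e$. The model contains the following walks.
\begin{enumerate}
\item With $\mu=\mu_{e_1}$ and $\nu=\mu_{-e_1}$, we get all the walks with horizontal cookies of \cite{Hol,Pham}. A cookie of bias $x\in[-1,1]$ corresponds to $\be_k(y)=(1+x)/2$.
\item With $\mu=\mu_b$ and $\nu=\mu_0$, we get the Benjamini--Wilson walk excited in an arbitrary direction $b$.
\item With general $\mu$ and $\nu$, we get the homogeneous walks of Menshikov, Popov, Ram\'\i rez and Vachkovskaia \cite{MPRV}, and one-cookie walks with long jumps as in \cite{DP}.
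\end{enumerate}
Environments are ordered entry by entry. For two laws of random environments, $\Qb\prec\Qb'$ means that they can be coupled so that $\be\le\be'$.

\begin{thm}\label{main}
Let $\mu$ and $\nu$ be arbitrary.
\begin{enumerate}
\item If $\be\le\be'$, then for every $s\in(0,1)$,
\[
\sum_{n\ge0}s^n\,\Eb_\be[\ep_n]\le\sum_{n\ge0}s^n\,\Eb_{\be'}[\ep_n].
\]
\item Assume that $\mu$ and $\nu$ have finite means and that $\Qb\prec\Qb'$. Suppose that $Y_n/n$ converges in probability under both annealed laws, and let $v(\Qb)$ and $v(\Qb')$ be the expectations of the limits. Then $v(\Qb')-v(\Qb)$ is a nonnegative multiple of $m_\mu-m_\nu$.
\end{enumerate}
\end{thm}

\noindent\emph{About the monotonicity.}
Van der Hofstad and Holmes \cite{vdHH} treated the Benjamini--Wilson walk for $d\ge9$ by a lace expansion. Holmes \cite{Hol} used the same method for cookies of both signs when $d\ge12$. Pham \cite{Pham} used cut times and a Girsanov transform for identical random cookies, either in sufficiently high dimension or for small cookies when $d\ge10$. His paper \cite{Pham2} has results in low dimensions for a large number of cookies. For nearest neighbor walks on $\Zb$, see \cite{Zer,Pet}.

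The closest result in spirit is due to Holmes and Salisbury \cite{HS}. They proved monotonicity for random walks in environments that take two values, by a coupling in which both walks read their steps from the same two sequences. They also showed that monotonicity can fail with three values, so the restriction to two laws cannot simply be dropped. Their walk is a Markov chain once the environment is fixed. We reduce cookie walks to that case.

\subsection{Once-excited random walk}

For $p\in[0,1]$, define $\be^p$ by $\be^p_1(y)=p$ and $\be^p_k(y)=0$ for $k\ge2$, and write $\Pb_p=\Pb_{\be^p}$. The step law is $p\mu+(1-p)\nu$ at a new site and $\nu$ at an old one. Let $R_n=|\{Y_0,\dots,Y_{n-1}\}|$, and set
\[
\ph_s(p)=(1-s)\sum_{n\ge0}s^n\,\Eb_p[\ep_n],\qquad \ph(p)=\inf_{0<s<1}\ph_s(p).
\]

\begin{thm}\label{lln}
Let $\mu$ and $\nu$ be arbitrary.
\begin{enumerate}
\item The function $\ph$ is nondecreasing, and $N_n/n\to\ph(p)$ in $L^1$. If $p>0$, then $R_n/n\to\ph(p)/p$ in $L^1$.
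\item For every $p$ and every $\eta>0$ there are $c,C>0$ such that, for all $u,t\ge0$,
\begin{equation}\label{ld}
\Pb_p\big(N_{u+t}-N_u\ge(\ph(p)+\eta)t\;\big|\;\F_u\big)\le Ce^{-ct}.
\end{equation}
\item If the means are finite, then $Y_n/n$ converges in $L^1$ to
\[
v(p)=m_\nu+\ph(p)(m_\mu-m_\nu).
\]
\end{enumerate}
\end{thm}

\noindent\emph{About the law of large numbers.}
For $\mu=\nu$, the statement on $R_n$ is the $L^1$ form of the Kesten--Spitzer--Whitman theorem. Almost sure convergence of $Y_n/n$ is known for bounded steps with $\nu$ centered and elliptic \cite{MPRV}, and for horizontal cookies when $d\ge6$ \cite{BSZ,Hol}. Our proof bounds the walk from above by restoring the cookies it has eaten. Holmes \cite{Hol} used this idea over blocks of three steps, where the comparison can be checked by hand. Theorem \ref{main} makes it available on every time scale.

\subsection{Strict monotonicity}

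\begin{thm}\label{strict}
Assume that $\mu$ and $\nu$ have finite support. Then $\ph$ is strictly increasing on the interval $I$ in each of the following cases.
\begin{enumerate}
\item $d\ge2$, $m_\nu=0$, the support of $\nu$ spans $\Rb^d$, $m_\mu\ne0$, and $I=[0,1]$.
\item $d\ge1$, $m_\nu\ne0$, and $I$ is the set of $p$ for which $v(p)\notin\{-\lambda m_\nu:\lambda\ge0\}$.
\item $d\ge6$, $\mu=\mu_{e_1}$, $\nu=\mu_{-\gamma e_1}$ with $\gamma\in[0,1]$, and $I=[0,1]$.
\end{enumerate}
\end{thm}

In case 1, $v(p)=\ph(p)m_\mu$. So the speed of the once-excited walk is strictly increasing in every dimension $d\ge2$, whatever the direction of the excitation and the shape of the steps. In case 2, $I$ contains $[0,1)$ unless $m_\mu$ is a negative multiple of $m_\nu$.

Case 3 is the walk ``excited against the tide'' of \cite{Hol}. It uses $\mu_{\alpha e_1}$ at new sites and $\mu_{-\gamma e_1}$ at old ones, where $\alpha,\gamma\in[0,1]$. Let $v_1(\alpha,\gamma)$ be its horizontal speed, which exists by Theorem \ref{lln}.

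\begin{cor}\label{tide}
For $d\ge2$, $v_1$ is nondecreasing in $\alpha$ and nonincreasing in $\gamma$. For $d\ge6$ and each $\gamma$, it is strictly increasing in $\alpha$ and vanishes at exactly one $\alpha\in[0,1]$.
\end{cor}

Holmes proved the second assertion for $d\ge12$. He conjectured the first for $d\ge2$, and a unique zero for $d\ge3$. We do not settle the last point: for $2\le d\le5$, our results do not exclude an interval of parameters with zero speed.

\medskip
The proofs have three ingredients.
\begin{itemize}
\item By Wilson's cycle popping \cite{Wil}, the exit law of a killed cookie walk is an average of exit laws of Markov chains. The average is the same for all starting points.
\item For these Markov chains, the gain from making one step excited is positive, because $\mu$ and $\nu$ commute. By averaging, the same is true for the cookie walk.
\item The derivative of $\ph_s$ is bounded below as soon as the cookies already eaten cost only a bounded number of future excited steps. We bound this cost by restarting the walk each time it meets its past.
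\end{itemize}
Sections \ref{S2}, \ref{S3} and \ref{S4} prove Theorems \ref{main}, \ref{lln} and \ref{strict} respectively.

\section{Proof of Theorem \ref{main}}\label{S2}

\subsection{The gain of an excited step}

Fix $s\in(0,1)$. For a bounded function $f$, write $\mu f(y)=\sum_x\mu(x)f(y+x)$, and define $\nu f$ in the same way. Then $\mu\nu f=\nu\mu f$. Set
\[
U_\be(y)=\Eb_{y,\be}\Big[\sum_{n\ge0}s^n\ep_n\Big]\in\Big[0,\frac1{1-s}\Big],
\qquad D_\be=1+s\,\mu U_\be-s\,\nu U_\be .
\]
Let $\theta_y\be$ be the environment obtained by deleting the first entry of the stack at $y$. Conditioning on the first step gives
\begin{equation}\label{dp}
U_\be(y)=s\,\nu U_{\theta_y\be}(y)+\be_1(y)\,D_{\theta_y\be}(y).
\end{equation}
Thus $D$ is the gain from making one step excited, including all its later effects. The main estimate is the following.

\begin{prop}\label{gain}
For every environment $\be$ and every $y$, we have $D_\be(y)\ge1-s$.
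\end{prop}

\subsection{Constant stacks}

Call an environment \emph{Markov} if $\be_k(y)=b(y)$ does not depend on $k$. The next lemma is an analytic counterpart of the coupling in \cite{HS}.

\begin{lem}\label{markov}
Proposition \ref{gain} holds for Markov environments.
\end{lem}

\begin{proof}
Let $u_j(y)=\Eb_{y,\be}[\sum_{n<j}s^n\ep_n]$ and $D^{(j)}=1+s\mu u_j-s\nu u_j$. The Markov property gives $u_{j+1}=b(1+s\mu u_j)+(1-b)s\nu u_j$. This can be written in two ways:
\[
u_{j+1}=s\nu u_j+bD^{(j)}=1+s\mu u_j-(1-b)D^{(j)}.
\]
We use the first expression in $\mu u_{j+1}$ and the second in $\nu u_{j+1}$. The terms $s^2\mu\nu u_j$ and $s^2\nu\mu u_j$ cancel, and we obtain
\[
D^{(j+1)}=1-s+s\,\mu\big(bD^{(j)}\big)+s\,\nu\big((1-b)D^{(j)}\big).
\]
Since $D^{(0)}=1$, induction gives $D^{(j)}\ge1-s$ for all $j$. Finally, $u_j\to U_\be$ uniformly.
\end{proof}

\subsection{Popping cycles}

\begin{lem}\label{mix}
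Suppose that the stacks of $\be$ are constant outside a finite set $F$. Then there is a random Markov environment $B$ such that
\[
U_\be(y)=\Eb\,[U_B(y)]\qquad\text{for all }y\in\Zb^d.
\]
\end{lem}

\begin{proof}
At each step, after drawing $\ep_n$, kill the walk with probability $1-s$. A killed walk goes to the cemetery $\partial_1$ if $\ep_n=1$, and to $\partial_0$ otherwise. The walk started at $y$ then ends at $\partial_1$ with probability $(1-s)U_\be(y)$.

Let $\bar F=F\cup\{\partial_0,\partial_1\}$. For $x\in F$, let $q_k(x,\cdot)$ be the law of the first point of $\bar F$ reached after the $k$-th departure from $x$. It depends only on $\be_k(x)$ and on the environment outside $F$, and it gives mass at least $1-s$ to the cemeteries. Take independent arrows $A_k(x)\in\bar F$ with laws $q_k(x,\cdot)$, and stack them under $x$ with $A_1(x)$ on top. A walk that follows $A_k(x)$ at its $k$-th departure from $x$ has the law of the killed walk observed on $\bar F$.

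If some top arrows form a directed cycle, possibly of length one, we may remove them. This is called popping the cycle. Almost surely each stack contains an arrow to a cemetery. Such an arrow is never removed, so popping must stop. By Wilson's lemma (\cite{Wil}, or \cite[Section 4.1]{LP}), which holds for arbitrary deterministic stacks, the set of removed arrows does not depend on the order of popping. Let $L(x)$ be the number of arrows removed at $x$. The remaining top arrows form a forest $T$ rooted at the two cemeteries. We need two facts about $(L,T)$.

First, the walk started at $y\in F$ ends at the root of $y$ in $T$. Indeed, each time the walk closes a loop, this loop is a cycle of top arrows, and we pop it. When the walk dies, its loop erasure is a path of top arrows from $y$ to a cemetery. None of these arrows can be popped later.

Second, let $a:F\to\Zb_+$. Let $E_a$ be the event that some sequence of pops removes exactly $a(x)$ arrows at each $x$. This event depends only on the arrows $A_k(x)$ with $k\le a(x)$. Since the order of popping is irrelevant, for any forest $t$ we have
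\[
\{L=a,\ T=t\}=E_a\cap\{A_{a(x)+1}(x)=t(x)\text{ for all }x\in F\}.
\]
Therefore
\begin{equation}\label{wilson}
\Pb(L=a,\ T=t)=\Pb(E_a)\prod_{x\in F}q_{a(x)+1}(x,t(x)).
\end{equation}

Let $B^a$ be the Markov environment equal to $\be_{a(x)+1}(x)$ at $x\in F$, and to $\be$ outside $F$. Apply \eqref{wilson} to $B^a$ in place of $\be$. It shows that the forest of $B^a$ has law proportional to $\prod_xq_{a(x)+1}(x,t(x))$. By \eqref{wilson} for $\be$, this is also the law of $T$ given $L=a$. The first fact, applied to both environments, now gives
\[
U_\be(y)=\sum_a\Pb(L=a)\,U_{B^a}(y),\qquad y\in F.
\]
For $y\notin F$, the entrance law into $\bar F$ is the same in all these environments, so the identity extends to $y$. We take $B=B^L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
Under the assumption of Lemma \ref{mix}, the same $B$ serves for all starting points. Hence $D_\be=\Eb[D_B]\ge1-s$ by Lemma \ref{markov}. For general $\be$, replace the stacks outside $F$ by zero and let $F\uparrow\Zb^d$. The functions $U$ converge pointwise and stay bounded, so the inequality passes to the limit.
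\end{proof}

\subsection{Comparison of two walks}

Fix $\be$. Consider any process started at $0$ whose $n$-th step is excited with conditional probability $a_n$ given $\F_n$. As before, the step has law $\mu$ if it is excited and $\nu$ if not. Let $\be^{[n]}=\theta_{Y_{n-1}}\cdots\theta_{Y_0}\be$ be what remains of $\be$ after $n$ steps, and put
\[
V_n=U_{\be^{[n]}}(Y_n),\qquad D_n=D_{\be^{[n+1]}}(Y_n),\qquad b_n=\be^{[n]}_1(Y_n).
\]
All three are $\F_n$-measurable. The conditional expectation of $\ep_n+sV_{n+1}$ is $s\nu U_{\be^{[n+1]}}(Y_n)+a_nD_n$. By \eqref{dp}, this means that
\begin{equation}\label{onestep}
\Eb[\ep_n+sV_{n+1}\mid\F_n]=V_n+(a_n-b_n)D_n .
\end{equation}
Multiplying by $s^n$ and summing, we get the usual verification identity of dynamic programming:
\begin{equation}\label{verif}
\sum_{n\ge0}s^n\Eb[\ep_n]-U_\be(0)=\sum_{n\ge0}s^n\,\Eb[(a_n-b_n)D_n].
\end{equation}
For the walk in an environment $\be'\ge\be$, we have $a_n\ge b_n$. Since $D_n\ge0$, this proves point 1 of Theorem \ref{main}. By translation, it also gives $U_\be\le U_{\be'}$ everywhere.

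For point 2, we may write $Y_n=S_{N_n}+S'_{n-N_n}$, where $S$ and $S'$ are random walks with step laws $\mu$ and $\nu$. In particular, $Y_n/n$ is uniformly integrable. Moreover,
\[
\Eb[Y_n]=nm_\nu+\Eb[N_n](m_\mu-m_\nu).
\]
There is nothing to prove if $m_\mu=m_\nu$. Otherwise, $\Eb[N_n]/n$ converges under both annealed laws. Each limit equals the limit of $(1-s)\sum_ns^n\Eb[\ep_n]$ as $s\uparrow1$. These limits are ordered by point 1, integrated over a monotone coupling. \qed

\section{Proof of Theorem \ref{lln}}\label{S3}

From now on $\be=\be^p$. The function $U_{\be^p}$ is then a constant $U^p$, and $\ph_s(p)=(1-s)U^p$. Since $\be^{[n]}\le\be^p$, Theorem \ref{main} gives
\begin{equation}\label{def}
h_n:=U^p-V_n\ge0
\end{equation}
along every path. The quantity $h_n$ is the cost of the cookies eaten before time $n$.

Under $\Pb_p$ we have $a_n=b_n$. By \eqref{onestep}, $M_n=\sum_{k<n}(\ep_k+sV_{k+1}-V_k)$ is a martingale with increments bounded by $2/(1-s)$. Rearranging the sum gives
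\begin{equation}\label{dec}
N_{u+t}-N_u=M_{u+t}-M_u+V_u-V_{u+t}+t\,\ph_s(p)-(1-s)\sum_{k=u+1}^{u+t}h_k .
\end{equation}
Choose $s$ with $\ph_s(p)<\ph(p)+\eta/2$. Then \eqref{def}, \eqref{dec} and Azuma's inequality give \eqref{ld}.

It follows that $\Eb_p[(N_n/n-\ph(p))_+]\to0$. Hence
\[
\limsup_{s\uparrow1}\ph_s(p)\le\limsup_{n\to\infty}\frac{\Eb_p[N_n]}n\le\ph(p).
\]
Since $\ph_s\ge\ph$ by definition, we conclude that
\begin{equation}\label{abel}
\lim_{s\uparrow1}\ph_s(p)=\ph(p).
\end{equation}
The Hardy--Littlewood Tauberian theorem, applied to the nonnegative sequence $\Eb_p[\ep_n]$, gives $\Eb_p[N_n]/n\to\ph(p)$. As the positive part of $N_n/n-\ph(p)$ tends to $0$ in $L^1$, so does the negative part.

Each $\ph_s$ is nondecreasing by Theorem \ref{main}, and therefore so is $\ph$. The claim on $R_n$ follows because $N_n-pR_n$ is a martingale with bounded increments. Point 3 follows from $Y_n=S_{N_n}+S'_{n-N_n}$, the strong law for $S$ and $S'$, and uniform integrability. \qed

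\section{Proof of Theorem \ref{strict}}\label{S4}

\subsection{A lower bound for the derivative}

Let $f_n$ be the indicator that $Y_n\notin\{Y_0,\dots,Y_{n-1}\}$, so that $b_n=pf_n$. Apply \eqref{verif} to the walk with parameter $p'$, keeping $\be=\be^p$:
\[
U^{p'}-U^p=(p'-p)\sum_{n\ge0}s^n\,\Eb_{p'}[f_nD_n].
\]
For fixed $s$, the $D_n$ are uniformly bounded. The law of the first $n$ steps is continuous in $p'$ in total variation. Hence $\ph_s$ is Lipschitz and differentiable, with
\begin{equation}\label{der}
\ph_s'(p)=(1-s)\sum_{n\ge0}s^n\,\Eb_p[f_nD_n]\ge0.
\end{equation}
Set $H(p)=\sup_{s,n}\Eb_p[h_n]$.

\begin{lem}\label{lower}
Let $p\in(0,1)$ satisfy $\ph(p)>0$ and $H(p)<\infty$. Let $r\ge1$ be an integer with $r\ge4H(p)/\ph(p)$. If $s^r\ge1/2$, then
\[
\ph_s'(p)\ge\tfrac14(1-p)^r\ph(p).
\]
\end{lem}

\begin{proof}
Fix $n$. Let $\Pb^*$ agree with $\Pb_p$ up to time $n$, and make the next $r$ steps unexcited. Apply \eqref{onestep} with $a_k=0$ to these steps and sum. Using $V_{n+r}\le U^p$, we get
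\[
p\sum_{j<r}s^j\,\Eb^*[f_{n+j}D_{n+j}]=\Eb^*[V_n-s^rV_{n+r}]\ge(1-s^r)U^p-H(p).
\]
Now $(1-s^r)U^p=\ph_s(p)(1+s+\dots+s^{r-1})\ge r\ph(p)/2$. So the right side is at least $r\ph(p)/4$.

On $\F_{n+r}$ we have $\Pb_p\ge(1-p)^r\Pb^*$. Since $D\ge0$, it follows that
\[
\sum_{j<r}s^j\,\Eb_p[f_{n+j}D_{n+j}]\ge\tfrac14(1-p)^r\,r\,\ph(p).
\]
Multiply by $(1-s)s^n$ and sum over $n$. By \eqref{der}, the left side is then at most $r\ph_s'(p)$.
\end{proof}

By \eqref{abel} and Fatou's lemma,
\[
\ph(p_2)-\ph(p_1)\ge\int_{p_1}^{p_2}\liminf_{s\uparrow1}\ph_s'(p)\,dp\qquad(p_1<p_2).
\]
It therefore suffices to show that $\ph(p)>0$ and $H(p)<\infty$ at each interior point of $I$.

\subsection{Restarting the walk}

Suppose that some times are declared \emph{exposed}. We require that the event that $n$ is exposed belongs to $\F_n$, and that almost surely there are infinitely many exposed times. For a stopping time $\si$, let
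\[
\psi(\si)=\inf\big\{k\ge\si:\ Y_k\in\{Y_0,\dots,Y_{\si-1}\}\big\}.
\]
Given $n$, let $\si_0$ be the first exposed time at or after $n$. Put $\psi_i=\psi(\si_i)$, and let $\si_{i+1}$ be the first exposed time strictly after $\psi_i$. All later times are infinite once $\psi_i=\infty$. We call $[\si_i,\psi_i]$ an \emph{attempt}, and say that it \emph{fails} if $\psi_i<\infty$. The total time spent waiting for attempts to start is
\[
\W_n=\si_0-n+\sum_{i:\,\psi_i<\infty}(\si_{i+1}-\psi_i).
\]

\begin{lem}\label{restart}
For all $s$ and $n$, we have $\Eb_p[h_n]\le\Eb_p[\W_n]$.
\end{lem}

\begin{proof}
We use the convention $s^\infty=0$. For stopping times $\si\le\tau$, optional stopping in \eqref{onestep} gives
\begin{equation}\label{os}
s^\si V_\si=\Eb_p\Big[\sum_{\si\le k<\tau}s^k\ep_k+s^\tau V_\tau\;\Big|\;\F_\si\Big].
\end{equation}
Drop the sum, and note that $(s^\si-s^\tau)U^p\le s^\si(\tau-\si)$. We obtain
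\begin{equation}\label{wait}
s^\si h_\si\le\Eb_p[s^\si(\tau-\si)+s^\tau h_\tau\mid\F_\si].
\end{equation}

Next let $\psi=\psi(\si)$. From time $\si$ until time $\psi$, the walk has the same law as a walk started at $Y_\si$ in the intact environment $\be^p$. By \eqref{def}, the remaining value of the latter walk is never larger than $U^p$. Hence
\[
s^\si U^p\le\Eb_p\Big[\sum_{\si\le k<\psi}s^k\ep_k+s^\psi U^p\;\Big|\;\F_\si\Big].
\]
Subtracting \eqref{os} with $\tau=\psi$ gives
\begin{equation}\label{try}
s^\si h_\si\le\Eb_p[s^\psi h_\psi\mid\F_\si].
\end{equation}

Apply \eqref{wait} and \eqref{try} alternately along $n\le\si_0\le\psi_0<\si_1\le\cdots$. The remainder tends to zero, because $h$ is bounded for fixed $s$ and $\si_i\ge i$. This gives $s^n\Eb_p[h_n]\le s^n\Eb_p[\W_n]$.
\end{proof}

In each of the three cases, we now choose the exposed times so that $\sup_n\Eb_p[\W_n]<\infty$.

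\subsection{Centered steps at old sites}

Consider case 1, with $p>0$ and $\ell=m_\mu/|m_\mu|$. We use the following results of \cite{MPRV}: see Theorems 1.1 and 1.2, the remark on bounded jumps after Theorem 1.2, Proposition 3.2 and Corollary 3.4 there.
\begin{itemize}
\item Almost surely, $\liminf Y_n\cdot\ell/n>0$.
\item There are regeneration times $\tau_1<\tau_2<\cdots$, with $Y_i\cdot\ell<Y_{\tau_k}\cdot\ell\le Y_j\cdot\ell$ whenever $i<\tau_k\le j$.
\item The variables $\tau_1,\tau_2-\tau_1,\tau_3-\tau_2,\dots$ are independent and square integrable. All but the first have the law of $\Delta:=\tau_2-\tau_1$.
\end{itemize}
The first statement gives $\ph(p)>0$.

Declare all times exposed, so that $\W_n$ is the number of failed attempts. Let $\tau$ be the first regeneration time at or after $n$. If $\si_i\le\tau$ and $\psi_i<\infty$, then $Y_{\psi_i}\in\{Y_0,\dots,Y_{\tau-1}\}$. This forces $\psi_i<\tau$, and so $\si_{i+1}\le\tau$. Thus $\W_n\le\tau-n$. Decomposing according to the last regeneration time before $n$, we get
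\[
\Eb_p[\tau-n]\le\Eb_p[\tau_1]+\sum_{j\ge1}\Eb_p[(\Delta-j)_+]\le\Eb_p[\tau_1]+\Eb_p[\Delta^2].
\]
Hence $H(p)<\infty$.

\subsection{A drift at old sites}

Consider case 2. The set $I$ is an interval, because $v(p)$ moves monotonically along a line starting from $v(0)=m_\nu$. Let $p\in I\cap(0,1)$. Choose $\ell$ with $\ell\cdot m_\nu>0$ and $\ell\cdot v(p)>0$, and put $\xi_n=\ell\cdot Y_n$. The process
\[
\xi_n-n\,\ell\cdot m_\nu-N_n\,\ell\cdot(m_\mu-m_\nu)
\]
is a martingale with bounded increments. We apply Azuma's inequality, together with \eqref{ld} when $\ell\cdot(m_\mu-m_\nu)<0$. This gives $c,C>0$ such that, for all $u$ and $t$,
\begin{equation}\label{drift}
\Pb_p(\xi_{u+t}-\xi_u\le ct\mid\F_u)\le Ce^{-ct}.
\end{equation}
The same bound then holds for stopping times $u$. Since the steps are bounded, $R_n$ grows linearly, and so $\ph(p)>0$.

Declare $n$ exposed if $\xi_n>\xi_i$ for all $i<n$. By \eqref{drift}, there is a constant $A$ with the following property: given any past, the probability that $\xi$ never drops by more than $A$ from its current value is at least $1/2$. Also, $\nu$ charges a step $x$ with $\ell\cdot x>0$. By first taking $\lceil A/(\ell\cdot x)\rceil$ such steps, we see that every attempt succeeds with conditional probability bounded below. So the expected number of attempts is bounded.

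If the walk is at distance $z$ below the running maximum of $\xi$, then \eqref{drift} bounds the expected wait for the next exposed time by $C(1+z)$. At a failure time we have $\xi_{\psi_i}<\xi_{\si_i}$, so \eqref{drift} also gives
\[
\Eb_p\big[(\psi_i-\si_i)1_{\psi_i<\infty}\mid\F_{\si_i}\big]\le C.
\]
At that time $z\le C(\psi_i-\si_i)$. Each attempt therefore adds at most a constant to $\Eb_p[\W_n]$. For the first wait, the distance below the maximum at time $n$ is at most $C\max\{t\le n:\xi_n\le\xi_{n-t}\}$. Its expectation is bounded by \eqref{drift}. Hence $H(p)<\infty$.

\subsection{Opposite drifts}

Consider case 3. Let $Z_n$ be the last $d-1$ coordinates of $Y_n$. This is a lazy simple random walk in dimension at least $5$, and its increments after time $n$ are independent of $\F_n$. Extend $Z$ independently to negative times, and include this extension in every $\F_n$. Lemma \ref{restart} remains valid for the enlarged filtration. Set
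\[
q_n=\Pb\big(Z_{[n,\infty)}\cap Z_{(-\infty,n)}=\emptyset\;\big|\;Z_j,\ j\le n\big),\qquad q=\Eb[q_0].
\]
In these dimensions cut times exist, that is, $q>0$ \cite{BSZ,Pham}. The walk is at a new site at each cut time, so $\ph(p)\ge pq$.

Declare $n$ exposed if $q_n\ge q/4$. Each attempt then succeeds with conditional probability at least $q/4$. Let $W_u$ be the least $j\ge1$ such that $u+j$ is exposed. For $t\ge1$, let
\[
g_t(z)=\sum_{j\ge t}\Pb(Z_j=z),\qquad \Psi_t(u)=\sum_{i<u}g_t(Z_i-Z_u).
\]
Given $\F_u$, the probability that $Z_{[u+t,\infty)}$ meets $Z_{(-\infty,u)}$ is at most $\Psi_t(u)$.

\begin{lem}\label{srw}
The probabilities $\Pb(\Psi_t(u)>t^{-1/4})$ and $\Pb(W_u>t)$ do not depend on $u$, and decay faster than any power of $t$.
\end{lem}

\begin{proof}
The first claim is stationarity. Since $\Pb(Z_j=z)\le Cj^{-5/2}$,
\[
\sup_z\sum_{i\ge0}\Eb[g_t(Z_i-z)]\le C\sum_{i\ge0}\sum_{j\ge t}(i+j)^{-5/2}\le C_1t^{-1/2}.
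\]
By time reversal, $\Psi_t(u)$ has the law of $\sum_{i\ge1}g_t(Z_i)$. Expand the $k$-th power of this sum, order the times, and use the Markov property. This gives $\Eb[\Psi_t(u)^k]\le k!\,(C_1t^{-1/2})^k$. Therefore
\[
\Pb(\Psi_t(u)>t^{-1/4})\le2\exp\big(-t^{1/4}/(2C_1)\big).
\]

The event $Z_{[u+t,\infty)}\cap Z_{[u,u+t)}=\emptyset$ is independent of the past at time $u$, and has probability at least $q$. Hence
\[
\Eb[q_{u+t}\mid Z_j,\ j\le u]\ge q-\Psi_t(u).
\]
Suppose that $\Psi_t(u)\le t^{-1/4}\le q/2$. Since $q_{u+t}\le1$, the time $u+t$ is then exposed with conditional probability at least $q/4$. Applying this at $u=0,t,\dots,(t-1)t$, we obtain for large $t$
\[
\Pb(W_0>t^2)\le(1-q/4)^t+2t\exp\big(-t^{1/4}/(2C_1)\big).\qedhere
\]
\end{proof}

Let $K$ be the number of attempts. It has a geometric tail, and $\Eb_p[K]\le4/q$. For a large integer $x$, let $G$ be the event that
\[
W_u\le\sqrt x\quad\text{and}\quad\Psi_{x^8}(u)\le x^{-2}\qquad\text{for all }u\in[n-1,\,n+x^{10}].
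\]
By Lemma \ref{srw}, the probability of $G^c\cup\{K>\sqrt x\}$ decays faster than any power of $x$. On $G\cap\{K\le\sqrt x\}$ there are two possibilities.
\begin{itemize}
\item Every failed attempt lasts less than $x^8$. Then all the waits begin before $n+x^{10}$, and so $\W_n\le x$.
\item Some failed attempt lasts at least $x^8$. The first such attempt starts before $n+x^{10}$, so it has $\Psi_{x^8}(\si_i)\le x^{-2}$. Conditioning at $\si_i$ and summing over $i$, we see that this has probability at most $x^{-2}\Eb_p[K]$.
\end{itemize}
Thus $\Pb_p(\W_n>x)\le Cx^{-2}$, uniformly in $n$ and $p$. It follows that $\sup_pH(p)<\infty$. This completes the proof of Theorem \ref{strict}. \qed

\begin{proof}[Proof of Corollary \ref{tide}]
The first assertion is Theorem \ref{main} for $\mu=\mu_{e_1}$ and $\nu=\mu_{-e_1}$, with $\be_1=(1+\alpha)/2$ and $\be_k=(1-\gamma)/2$ for $k\ge2$.

Let $d\ge6$. In the notation of case 3, $p=(\alpha+\gamma)/(1+\gamma)$ and
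\[
v_1=\frac{(1+\gamma)\ph(p)-\gamma}{d}.
\]
So $v_1$ is strictly increasing in $\alpha$. Taking expectations in \eqref{dec}, dividing by $t$ and letting $t\to\infty$ gives
\[
0\le\ph_s(p)-\ph(p)\le(1-s)H(p).
\]
Hence $\ph$ is a uniform limit of continuous functions, and is continuous.

At $\alpha=0$ no step has a positive drift, so $v_1\le0$. At $\alpha=1$, the walk is at a new site whenever $Z$ is. Thus $\ph(1)$ is at least the escape probability of $Z$, which is $(d-1)/(d\,G_{d-1})$. Here $G_k$ is the Green function at the origin of simple random walk on $\Zb^k$. It decreases with $k$ \cite[Lemma C.1]{HaSl}, and $G_3<1.52$. Therefore $\ph(1)>1/2$, which gives $v_1(1,\gamma)>0$. So $v_1(\cdot,\gamma)$ has exactly one zero.
\end{proof}

\end{document}
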